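\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Zb}{\mathbf{Z}}
\newcommand{\pb}{\mathbf{p}}
\newcommand{\qb}{\mathbf{q}}
\newcommand{\ub}{\mathbf{u}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ul}[1]{\underline{#1}}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ad}{ad}

\title{A bijection for the 2D Toda hierarchy\\ of double Hurwitz numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

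\begin{document}
\maketitle

\begin{abstract}
The generating function for double Hurwitz numbers is a $\tau$-function of the 2D Toda hierarchy. The resulting identities between branched coverings are given a bijective proof, valid for all degrees, all genera and all pairs of ramification profiles. The hierarchy is written as a two-parameter family of identities without subtractions, whose first member is the Toda equation. For each of them an explicit bijection, computable in polynomial time, is constructed between the coverings counted by the two sides. In genus $g$, both sides are supplied with $g$ auxiliary bits. These select a path in the monodromy graph of the covering, which is cut out, rearranged by a bubble sort, and glued back as a set of paths. The method also applies to every equation of the KP hierarchy. Applications include a bijective proof of the Dubrovin--Yang--Zagier recursion, and an algorithm that generates an exactly uniform random Hurwitz covering in expected time polynomial in both the degree and the genus.
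\end{abstract}

\section{Introduction}

The enumeration of paths in the Cayley graph of the symmetric group is governed, in many cases, by integrable hierarchies. The basic example is Okounkov's theorem \cite{Ok} that double Hurwitz numbers are the coefficients of a 2D Toda $\tau$-function \cite{UT}, which proved a recursion conjectured by Pandharipande \cite{Pa}. Guay-Paquet and Harnad \cite{GH} showed that this example belongs to a family of $\tau$-functions of hypergeometric type \cite{OS}, all of which count such paths. The same circle of ideas gives the quadratic recursions for Hurwitz numbers \cite{DYZ}, for triangulations \cite{GJ} and for other maps \cite{CC, Lo2}.

These proofs begin by passing to the basis of irreducible characters, in which the equations become Pl\"ucker relations. The equations themselves, however, are statements about coverings. Let $h_{d,r}$ be the number of $r$-tuples of transpositions that generate $S_d$ and have product the identity, and put $H_d=\sum_r h_{d,r}\,\beta^r/(d!\,r!)$. The Toda equation reads
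\begin{equation}\label{simple}
\sum_{d\ge1} d^2H_d\,z^{d-1}=\exp\Big(\sum_{d\ge1}\big(e^{d\beta}-2+e^{-d\beta}\big)H_d\,z^d\Big).
\end{equation}
The left side counts connected coverings of degree $d$ with two distinguished points. The right side counts sets of connected coverings of total degree $d-1$, each carrying a sign and a positive even number of marked points. It is a well-known problem to explain such identities by an operation on the surfaces; it is recorded as open in \cite{Lo2}, both for Hurwitz numbers and for maps. For maps, the published bijections treat the case of one face \cite{CFF} and that of genus zero \cite{Lo1, Sch}. For Hurwitz numbers there are bijective proofs of the genus zero formulae \cite{DPS2}, but we know of no bijection that accounts for \eqref{simple} in higher genus.

The purpose of this work is to construct one, for double Hurwitz numbers with arbitrary profiles and for a system of equations equivalent to the whole hierarchy. The main result is Theorem~\ref{main}. Its proof uses no characters, no fermions and no cancellations. The bijection is between two sets of coverings that have both been multiplied by $\{0,1\}^g$, where $g$ is the genus. Auxiliary powers of $2$ occur in a similar way in the bijection of Chapuy, F\'eray and Fusy for one-face maps \cite{CFF}.

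The construction, given in Section~\ref{sec:bijection}, has two parts. The first removes the topology from the problem. The $g$ bits are used to choose a mod~$2$ chain joining the distinguished points in the monodromy graph of Cavalieri, Johnson and Markwig \cite{CJM}. This chain consists of closed loops and of paths, which we call \emph{strands}. Everything outside the strands, including all the handles, is left untouched. The second part is a bijection between two kinds of systems of strands. It sorts the branch points on the strands by exchanging neighbours, and rests on one identity between intervals of integers.

Two earlier ideas lie behind this. The first is that the bilinear equations are invariant under a Virasoro algebra acting on the difference of two sets of flow variables \cite{Se, WY}; our exchange move is a bijective form of its commutation relation. The second is the computation of double Hurwitz numbers by repeated commutation, as in Johnson's algorithm \cite{Jo}. Decompositions into pairs of pants have also recently been used to prove bijectively a different identity, the topological recursion for maps \cite{BGM}.

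Section~\ref{sec:examples} contains the applications. We first derive the recursion of \cite{DYZ}, and then give a bijection for each equation of the KP hierarchy (Theorem~\ref{kp}). Next we show that a uniform random covering of degree $d$ and genus $g$, with bounded ramification indices, can be generated exactly in expected time polynomial in $d$ and $g$ (Theorem~\ref{sampling}). An exact generator was known in genus zero \cite{DPS1}, and an asymptotically uniform one for factorizations of a long cycle in fixed genus \cite{FLT}. The usual cut-and-join recursion does not give such a bound, since it runs through all partitions of $d$. Finally, we derive the equations for the other $\tau$-functions of \cite{GH} from the same bijection. That last derivation involves signs, and we do not obtain a bijection without signs for monotone Hurwitz numbers.

\section{Monodromy graphs, strands and the sorting bijection}\label{sec:bijection}

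\subsection{Coverings and the Toda equations}

A \emph{covering} with $r$ steps consists of a finite set of \emph{sheets}, a permutation $\pi_0$ of the sheets, and steps numbered $1,\dots,r$. Step $t$ is either a transposition $\sigma_t$, in which case $\pi_t:=\sigma_t\pi_{t-1}$, or a \emph{mark}, which is the choice of one sheet, in which case $\pi_t:=\pi_{t-1}$. The cycles of $\pi_0$ are the \emph{inputs} and those of $\pi_r$ are the \emph{outputs}. The \emph{components} are the orbits of the group generated by $\pi_0$ and the $\sigma_t$. A covering without marks describes a branched covering of the Riemann sphere with $r$ simple branch points and arbitrary ramification over $0$ and $\infty$. We write $\ul a:=\{1,\dots,a\}$.

Let $\pb=(p_1,p_2,\dots)$ and $\qb=(q_1,q_2,\dots)$, and define
\begin{equation}
F_N(\pb,\qb):=\sum_{d\ge1}\frac1{d!}\sum\frac{\beta^r}{r!}\,N^{\#\text{marks}}\,p_{\cyc(\pi_r)}\,q_{\cyc(\pi_0)},\qquad \tau_N:=e^{F_N},
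\end{equation}
where the inner sum is over connected coverings with set of sheets $\ul d$. The coefficients of $F_0$ are the double Hurwitz numbers. For $N=0,\pm1$, the series $\tau_N$ is Okounkov's $\tau$-function in the normalization of \cite[\S3.1]{GH}; other values of $N$ amount to a rescaling. With $\pb\pm[x]:=(p_k\pm x^k)_{k\ge1}$, the equations to be proved are
\begin{equation}\label{toda}
mn\,\frac{\partial^2F_0}{\partial p_m\partial q_n}
=[x^{m-1}y^{n-1}]\;\frac{\tau_1(\pb+[x],\qb+[y])\;\tau_{-1}(\pb-[x],\qb-[y])}{\tau_0(\pb,\qb)^2},\qquad m,n\ge1 .
\end{equation}
The case $m=n=1$ is the Toda equation.

\begin{remark}
By W\!ick's theorem, every 2D Toda $\tau$-function satisfies \eqref{toda} at every lattice site, so the identities themselves are not new. They form a complete system in the following sense. Suppose that each $\tau_N$ restricts to a nonzero constant on $\pb=0$ and on $\qb=0$. Then \eqref{toda}, imposed at all sites, determines the $\tau_N$ from these constants, by induction on the degree. Any choice of constants is realized by a $\tau$-function of hypergeometric type. For such series, \eqref{toda} is therefore equivalent to the whole hierarchy.
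\end{remark}

Fix lists $\mu=(\mu_1,\dots,\mu_k)$ and $\nu=(\nu_1,\dots,\nu_l)$ of positive integers. An \emph{ordinary boundary} of type $(\mu,\nu)$ consists of $k$ numbered outputs of lengths $\mu_i$ and $l$ numbered inputs of lengths $\nu_j$, each with a distinguished sheet, its \emph{root}. All other inputs and outputs, and all marks, are called \emph{special}. We consider two sets of isomorphism classes of coverings with $r$ steps and an ordinary boundary of type $(\mu,\nu)$.
\begin{itemize}
\item $\cX=\cX_r(m,n;\mu,\nu)$ consists of the connected coverings without marks that have one special output, of length $m$, and one special input, of length $n$, both rooted.
\item $\cY=\cY_r(m,n;\mu,\nu)$ consists of the coverings, possibly disconnected or empty, with the following structure. The sheets of the special outputs are labelled bijectively by $\ul{m-1}$, and those of the special inputs by $\ul{n-1}$. In each component the total number of marks, special inputs and special outputs is even and positive. Each component carries a sign $\pm$.
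\end{itemize}
These objects have no nontrivial automorphisms, since every component contains a root or a labelled sheet. In the logarithm of the quotient in \eqref{toda}, a connected covering with $j$ special items has weight $1+(-1)^j$ if $j>0$, and weight $0$ if $j=0$. Apply $\prod_i\mu_i\partial_{p_{\mu_i}}\prod_j\nu_j\partial_{q_{\nu_j}}$ at $\pb=\qb=0$ and take the coefficient of $\beta^r/r!$. By the exponential formula, \eqref{toda} is equivalent to
\begin{equation}\label{count}
(m-1)!\,(n-1)!\;|\cX|=|\cY|\qquad\text{for all }r,\mu,\nu .
\end{equation}
We define $g$ by
\begin{equation}\label{genus}
2g:=r-k-l .
\end{equation}
By the Riemann--Hurwitz formula, it is the genus of the coverings in $\cX$.

\subsection{The monodromy graph}

We say that step $t$ \emph{destroys} the cycles of $\pi_{t-1}$ that contain the sheets it involves, and \emph{creates} the cycles of $\pi_t$ that contain them. A transposition destroys two cycles and creates one, or the reverse. A mark destroys a cycle and creates it again.

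The \emph{monodromy graph} $\Gamma$ has a vertex for each step and a leaf for each input and each output. Each cycle gives an edge, running from the step that creates it (or from its input) to the step that destroys it (or to its output). In addition, each mark is joined to a leaf of its own by an edge of length zero. A leaf is special if the input, output or mark it comes from is special. The components of $\Gamma$ correspond to those of the covering.

Every step now has three half-edges, its \emph{ports}. The \emph{charge} of a port is $w$ for a created cycle of length $w$, it is $-w$ for a destroyed one, and it is $0$ for the leaf of a mark. The three charges add up to zero. The \emph{piece} of step $t$ is the one-step covering obtained by restricting $\pi_{t-1}$ and the step to the cycles it destroys. Up to isomorphism, a covering is the same as the collection of its pieces, inputs and outputs, together with a \emph{gluing} along each edge of positive length, that is, an isomorphism between the cycles at its two ends.

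\begin{lemma}\label{rigid}
Let $(c_1,c_2,c_3)\ne(0,0,0)$ be integers with sum zero. Up to isomorphism there is exactly one piece with ports numbered $1,2,3$ and having these charges. It has no nontrivial automorphism that preserves the numbering.
\end{lemma}

\begin{proof}
If one charge is zero, the others are $\pm w$, and the piece is a $w$-cycle with a chosen sheet. Otherwise exactly two charges have the same sign. If they are negative, the piece is determined by two numbered cycles with a sheet chosen in each, namely the two sheets transposed. If they are positive, the same applies to the two cycles created, because $\pi_{t-1}=\sigma_t\pi_t$.
\end{proof}

In each of these pieces we fix, once and for all, a root on every port of nonzero charge. A port of charge $\pm w$ is then a copy of $\Zb/w$. A gluing between two rooted cycles of length $w$ is an element of $\Zb/w$, called a \emph{twist}.

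\subsection{Strands and frames}\label{sec:frames}

Consider an element of $\cX$, or an element of $\cY$ with its signs forgotten. Let $J$ be a set of edges of $\Gamma$ such that every step meets $0$ or $2$ edges of $J$, and the edge at a leaf belongs to $J$ exactly when the leaf is special. Then $J$ is a disjoint union of closed loops and of paths joining the special leaves in pairs. These paths are the \emph{strands}. A \emph{decoration} is such a set $J$ together with an orientation of each strand. For $\cX$ we require that the unique strand be oriented from the input to the output. Let $\cX^\sharp$ and $\cY^\sharp$ be the sets of decorated coverings.

\begin{lemma}\label{bits}
The sets $\cX$ and $\cY$ are empty unless $g$ is a nonnegative integer. In that case there are explicit bijections
\[
\cX\times\{0,1\}^g\simeq\cX^\sharp,\qquad \cY\times\{0,1\}^g\simeq\cY^\sharp .
\]
\end{lemma}

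\begin{proof}
Take a component of $\Gamma$ with $r'$ steps, $\ell$ ordinary leaves and $2s\ge2$ special leaves. It has $r'+\ell+2s$ vertices and $(3r'+\ell+2s)/2$ edges, so its first Betti number is
\[
b=\tfrac12(r'-\ell)-s+1 .
\]
Choose a spanning tree. The conditions on $J$ prescribe the parity of its degree at each vertex, with an even number of odd vertices. Hence every subset of the $b$ edges outside the tree extends uniquely to an admissible $J$.

For $\cX$ there is one component, with $s=1$ and $b=g$. For $\cY$, a decoration of the component is given by $b+s=1+\frac12(r'-\ell)$ bits, the last $s$ of which orient the strands. We take the first bit to be the sign of the component. The remaining numbers $\frac12(r'-\ell)=b+s-1$ are nonnegative integers, and their sum over the components is $g$. The trees, and the order of the components, edges and strands, can be chosen canonically, since every component contains a root or a labelled sheet.
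\end{proof}

Let $V\subset\ul r$ be the set of steps that lie on strands. At $v\in V$, give the number $1$ to the port by which the strand arrives, $2$ to the port by which it leaves, and $3$ to the remaining one. The third port has nonzero charge, because all edges of length zero lie on strands. Define the \emph{flux} of $v$ as
\begin{equation}
f_v:=c_1+c_2=-c_3\neq0,
\end{equation}
and let $f$ be the word formed by the fluxes, in increasing order of $v$.

The \emph{frame} of the decorated covering is what remains when the strands are removed. It consists of:
\begin{itemize}
\item the set $V$, and for each $v\in V$ a single rooted port of charge $-f_v\ne0$;
\item the pieces at the steps outside $V$, none of which is a mark, and the ordinary boundary;
\item gluings that match each ordinary input and each port of positive charge with a later port of negative charge or with an ordinary output, all of these being used exactly once;
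\item a set of disjoint closed loops in the resulting graph.
\end{itemize}
Every component of this graph contains an element of $V$, because every component of $\Gamma$ contains a strand. We call \emph{frame} any isomorphism class of such data with this last property. The definition makes no reference to $\cX$ or $\cY$.

The strands are described separately, as follows. Let $f=(f_1,\dots,f_h)$ be any word of integers, where now zeros are allowed. A \emph{strand} on $f$ is a sequence of distinct positions $i_1,\dots,i_s\in\ul h$, with $s\geq1$, together with integers $x_0,\dots,x_s$, its \emph{currents}, such that $x_j=x_{j-1}+f_{i_j}$ and
\begin{equation}\label{causal}
x_j>0\ \text{ if } i_j<i_{j+1},\qquad x_j<0\ \text{ if } i_j>i_{j+1}\qquad(0<j<s),
\end{equation}
and with a twist in $\Zb/|x_j|$ for each $0<j<s$. Position $i_j$ has a first port of charge $-x_{j-1}$ and a second port of charge $x_j$. Condition \eqref{causal} says that every cycle is created before it is destroyed. The first port of $i_1$ and the second port of $i_s$ are called \emph{free}. We define two sets of \emph{configurations}.
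\begin{itemize}
\item An element of $\cA_{m,n}(f)$ is a single strand through all positions, with first current $n$ and last current $m$, and with a twist at each free port. For the empty word, $\cA_{m,n}$ is $\Zb/m$ if $m=n$, and is empty otherwise.
\item An element of $\cB_{m,n}(f)$ is a set of strands that partition the positions, together with any number of \emph{bare strands}. A bare strand is a cycle of sheets, with one of two orientations (input to output, or the reverse). The sheets of the free ports of positive charge carry output labels, those of the free ports of negative charge carry input labels, and those of the bare strands carry both. Each output label in $\ul{m-1}$ and each input label in $\ul{n-1}$ is used exactly once. Free ports of charge zero are allowed.
\end{itemize}

\begin{lemma}\label{frames}
There are explicit bijections
\[
\cX^\sharp\simeq\bigsqcup_{\text{frames}}\cA_{m,n}(f),\qquad
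\cY^\sharp\simeq\bigsqcup_{\text{frames}}\cB_{m,n}(f),
\]
where both unions are over the same set of frames, and $f$ is the word of the frame.
\end{lemma}

\begin{proof}
A decorated covering determines a frame. It also determines a configuration, by recording the order in which the strands visit the steps, the charges of their ports, and the gluings along their edges.

Conversely, take a frame and a configuration on its word. Each $v\in V$ then has three charges with sum zero, the third being nonzero, so Lemma~\ref{rigid} supplies its piece. Perform the gluings prescribed by the frame and by the twists. Attach each free port to a special output, a special input or the leaf of a mark, according as its charge is positive, negative or zero, and add the bare strands. (For the empty word, an element of $\cA_{m,m}$ is a special input glued directly to a special output.) All gluings go forward in time, so the result is a decorated covering.

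By the condition on the frame, each of its components contains a strand. It is therefore connected in the first case. In the second case each component has a positive even number of special leaves. Since the pieces on $V$ have no automorphisms, the two constructions are mutually inverse on isomorphism classes.
\end{proof}

\subsection{Sorting}\label{sec:sorting}

It remains to compare $\cA_{m,n}(f)$ with $\cB_{m,n}(f)$. We show that they obey the same recursions.

\begin{lemma}[Exchange]\label{exchange}
Let $\cC$ stand for either $\cA_{m,n}$ or $\cB_{m,n}$. For $a>b$ there is an explicit bijection
\begin{equation}\label{eq:exchange}
\cC(\dots,a,b,\dots)\;\simeq\;\cC(\dots,b,a,\dots)\;\sqcup\;\big(\,\ul{a-b}\times\cC(\dots,a+b,\dots)\big).
\end{equation}
\end{lemma}

\begin{proof}
Call the two positions $A$ and $B$, after their fluxes. Any other position comes before both or after both. So if $A$ and $B$ are not consecutive on a strand, interchanging their times preserves \eqref{causal}. This gives a bijection between the configurations of this kind on the two words.

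If $A$ and $B$ are consecutive on a strand, contract the edge between them, keeping all other currents, twists and labels. The result is a configuration on $(\dots,a+b,\dots)$. Fix such a configuration, and let $x$ be the current entering the merged position. We list its preimages.

On the word $(\dots,a,b,\dots)$, the strand can visit $A$ and then $B$ if $x+a>0$, with $x+a$ possible twists. It can visit $B$ and then $A$ if $x+b<0$, with $|x+b|$ possible twists. Encode the twists in the first case by nonnegative integers and in the second by negative ones. The preimages are then indexed by
\[
I=\{i\in\Zb:\ 0\le i<x+a\ \text{ or }\ x+b\le i<0\}.
\]
In the same way, the preimages on the word $(\dots,b,a,\dots)$ are indexed by
\[
I'=\{i\in\Zb:\ 0\le i<x+b\ \text{ or }\ x+a\le i<0\}.
\]
In each of the three cases $x+b\ge0$, $\;x+b<0<x+a$ and $x+a\le0$, we have
\begin{equation}
I=I'\sqcup\{x+b,\dots,x+a-1\}.
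\end{equation}
The last set has $a-b$ elements, whatever the value of $x$.
\end{proof}

Let $L(a,m-1)$ denote the set of lists of $a$ distinct elements of $\ul{m-1}$.

\begin{lemma}[Removal]\label{removal}
Suppose that the last letter of $f$ is $a\ge0$, and let $f'$ be the word obtained by deleting it. If $a\ge m$, then $\cA_{m,n}(f)$ and $\cB_{m,n}(f)$ are empty. Otherwise there are explicit bijections
\begin{align}
\cA_{m,n}(f)&\simeq\ul m\times\cA_{m-a,n}(f'),\\
\cB_{m,n}(f)&\simeq\ul m\times L(a,m-1)\times\cB_{m-a,n}(f').
\end{align}
The same holds for a first letter $-a\le0$, with the roles of $m$ and $n$ interchanged.
\end{lemma}

\begin{proof}
Let $c_1,c_2$ be the charges of the last position, so that $c_1+c_2=a$. By \eqref{causal}, a port of this position with nonnegative charge must be free.

In $\cA_{m,n}(f)$ no charge is zero, and the only free port of positive charge is the end of the strand. Hence $c_2=m$ and $c_1=-(m-a)<0$. Delete the position and record the twist at its second port. The twist at its first port becomes the final twist of the shorter strand.

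In $\cB_{m,n}(f)$ the last position carries at least $a$ output labels, so $a\le m-1$. There are two cases.

(i) Both charges are nonnegative. The position then forms a strand by itself. Delete it, and record $c_1\in\{0,\dots,a\}$ and the list of its $a$ labels, read from the roots, first port first.

(ii) The charges are $-w$ and $w+a$ with $w\ge1$. Read the labels $j_1,\dots,j_{w+a}$ of the positive port, starting from its root. Record the list $(j_1,\dots,j_a)$. Write the remaining labels, in order, on the sheets of the negative port, starting from its root. If that port is glued to an earlier one, transport the labels through the gluing; the earlier port becomes free. If it is free, it now carries both input and output labels, and becomes a bare strand with the same orientation. Delete the position and record $j_{a+1}$, which is one of the $m-1-a$ remaining output labels.

Case (ii) can be reversed. The label $j_{a+1}$ identifies the end of a strand at which the position is to be inserted, and also the sheet that is matched with the root of its negative port. The orientation of that strand determines the order of the two ports.

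In both cases, renumber the remaining output labels in increasing order. Besides the list and the smaller configuration, we have recorded one of $(a+1)+(m-1-a)=m$ possibilities.

The last assertion follows by reversing time, which changes the signs of all charges and interchanges inputs and outputs.
\end{proof}

\begin{proposition}\label{sort}
For every word $f$ there is an explicit bijection
\[
\cA_{m,n}(f)\times S_{m-1}\times S_{n-1}\simeq\cB_{m,n}(f).
\]
For a word of length $h$, the bijection and its inverse are computed in $O(h^3)$ exchanges and removals.
\end{proposition}

\begin{proof}
We use induction on the length of $f$, and then on the number of pairs $i<j$ with $f_i>f_j$.

For the empty word, both sides are empty unless $m=n$. An element of $\cB_{m,m}$ is then a bijection between the input and output labels, together with a permutation of $\ul{m-1}$ whose cycles are each given one of two orientations. Insert the labels in increasing order. Label $i$ either follows one of the $i-1$ earlier labels or begins a new cycle, with either orientation. These $i+1$ choices encode the oriented permutations by $\ul2\times\dots\times\ul m\simeq\ul m\times S_{m-1}$, as required.

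If the last letter of $f$ is nonnegative, apply Lemma~\ref{removal} to both sides, using $S_{m-1}\simeq L(a,m-1)\times S_{m-1-a}$. Otherwise, if the first letter is nonpositive, apply its mirror image. In the remaining case the first letter is positive and the last is negative, so there are adjacent letters $a>b$. Apply Lemma~\ref{exchange} to both sides at the first such pair.

To compute the image of an element, follow the moves on one side until the word is empty, recording the choices, and then undo the same moves on the other side. At most $h^2$ interchanges occur between two moves that shorten the word.
\end{proof}

For example, let $m=n=1$ and $f=(a,-a)$ with $a\ge1$. The strand in $\cA_{1,1}(f)$ visits the positions in increasing order, with $a+1$ twists, or in decreasing order, with $a-1$ twists. An element of $\cB_{1,1}(f)$ is a strand between two marks, with $2$ orientations and $a$ twists. One exchange identifies both sets with $\ul{2a}$.

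\subsection{The bijection}

Combining these constructions gives the main result.

\begin{theorem}\label{main}
Let $m,n\ge1$, and let $r,\mu,\nu$ be such that the number $g$ in \eqref{genus} is a nonnegative integer. There is an explicit bijection
\begin{equation}
\cX_r(m,n;\mu,\nu)\times S_{m-1}\times S_{n-1}\times\{0,1\}^g\;\simeq\;\cY_r(m,n;\mu,\nu)\times\{0,1\}^g .
\end{equation}
It preserves the frame, and both it and its inverse are computable in time polynomial in $r$ and the number of sheets. In particular, the equations \eqref{toda} hold.
\end{theorem}

\begin{proof}
By Lemmas~\ref{bits} and~\ref{frames}, the left side is in bijection with the union over all frames of the sets $\cA_{m,n}(f)\times S_{m-1}\times S_{n-1}$. By the same lemmas, the right side is in bijection with the union of the sets $\cB_{m,n}(f)$. Apply Proposition~\ref{sort} for each frame.

The two lemmas require only spanning trees and the cutting and gluing of cycles. The word has length at most $r$, and its letters are at most the number $d$ of sheets in absolute value. All fluxes and currents met during the sorting are therefore $O((r+1)d)$, and the running time is polynomial. Finally, \eqref{count} follows, since both of its sides vanish for the other values of $g$.
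\end{proof}

\begin{remark}
The algebraic counterpart of the construction is as follows. Write the sum of two copies of the cut-and-join operator in terms of the sums and differences of the two sets of variables. The differences then enter only through Virasoro generators. The edges of $J$ are those that carry difference variables, and \eqref{eq:exchange} is the Virasoro commutation relation. The central term does not appear because it is accounted for by the closed loops, which belong to the frame.
\end{remark}

\section{Examples}\label{sec:examples}

\subsection{Simple Hurwitz numbers}

Take $m=n=1$ and $\mu=\nu=(1^{d-1})$. Then $\cX$ has $d!\,h_{d,r}$ elements: the inputs number the sheets, and the outputs are numbered independently. In $\cY$ the only special items are the marks. Theorem~\ref{main} is thus a bijective form of \eqref{simple}.

Now distinguish one of the $d-1$ ordinary inputs. In the corresponding element of $\cY$, detach the component that contains it, say of degree $b$, together with its share of the bits. The other components and the other bits form an element of the right side of Theorem~\ref{main} in degree $a=d-b$. The inverse bijection turns them into one connected covering of degree $a$. This is a bijective proof of the recursion of Dubrovin, Yang and Zagier \cite{DYZ}, in the form
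\begin{equation}
(d-1)\,d^2H_d=\sum_{\substack{a+b=d\\ a,b\ge1}}a^2\,b\,\big(e^{b\beta}-2+e^{-b\beta}\big)H_aH_b .
\end{equation}

\subsection{The KP hierarchy}

Let $\ub=(u_1,u_2,\dots)$, and write $\partial_k:=\partial/\partial u_k$ and $\partial_\lambda:=\prod_i\lambda_i\partial_{\lambda_i}$. The KP hierarchy for $\tau=\tau_0$, in the variables $\pb$, is the condition $Q\Phi=0$, where $\Phi(\ub):=\tau(\pb+\ub)\,\tau(\pb-\ub)$ and
\begin{equation}
Q:=\Res_{z=0}V(z)\,dz,\qquad V(z):=\exp\Big(2\sum_{k\ge1}\frac{u_kz^k}{k}\Big)\exp\Big(-\sum_{k\ge1}z^{-k}\partial_k\Big).
\end{equation}
By an \emph{equation of the hierarchy} we mean a homogeneous linear combination of the coefficients of $Q\Phi$, written as
\begin{equation}\label{hirota}
\sum_\lambda c_\lambda\,\partial_\lambda\Phi(0)=0,\qquad c_\lambda\in\Zb .
\end{equation}
Since $\Phi$ is even, we may drop the partitions $\lambda$ of odd length.

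Let $\cZ_r(\lambda;\mu,\nu)$ be the set of coverings with $r$ steps, no marks, an ordinary boundary of type $(\mu,\nu)$, no special inputs, and numbered, rooted special outputs of lengths $\lambda_i$. We require that each component contain a positive even number of special outputs and carry a sign. As for \eqref{count}, these sets are counted by $\partial_\lambda\Phi(0)/\tau^2$.

\begin{theorem}\label{kp}
For every equation \eqref{hirota} of the KP hierarchy, and all $r,\mu,\nu$ for which the number $g$ in \eqref{genus} is a nonnegative integer, there is a bijection
\[
\bigsqcup_{c_\lambda>0}\ul{c_\lambda}\times\cZ_r(\lambda;\mu,\nu)\times\{0,1\}^g\;\simeq\;
\bigsqcup_{c_\lambda<0}\ul{|c_\lambda|}\times\cZ_r(\lambda;\mu,\nu)\times\{0,1\}^g .
\]
It preserves the frame, and is composed of exchanges and of one finite table that depends only on the equation.
\end{theorem}

\begin{proof}
Let $\cC_\lambda(f)$ be the set of systems of strands that partition the positions of $f$ and whose free ports are glued bijectively, with twists, to outputs of lengths $\lambda_i$. The proofs of Lemmas~\ref{bits} and~\ref{frames} for $\cY$ show that $\cZ_r(\lambda;\mu,\nu)\times\{0,1\}^g$ is in bijection with the union over frames of the sets $\cC_\lambda(f)$. Lemma~\ref{exchange} holds for $\cC_\lambda$ with the same proof. By repeated exchanges it suffices to treat weakly increasing words.

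If $\cC_\lambda(f)$ is not empty, the first position has two ports of positive charge, so $f_1\ge2$. Moreover $\sum_i f_i=|\lambda|$. Only finitely many weakly increasing words remain, and the table exists provided that
\begin{equation}\label{table}
\sum_\lambda c_\lambda\,|\cC_\lambda(f)|=0
\end{equation}
for each of them.

On such a word all fluxes are at least $2$. So each position, taken in order of time, either begins a new strand or prolongs one end of an existing strand. Hence
\[
|\cC_\lambda(f)|=\partial_\lambda\big(M_{f_h}\cdots M_{f_1}1\big)(0),\qquad
M_a:=\sum_{w\ge1}w\,u_{w+a}\,\partial_w+\sum_{i=1}^{a-1}u_iu_{a-i}.
\]
Moving $M_a$ through each of the two exponentials in $V(z)$ gives
\[
[M_a,V(z)]=\frac{\partial}{\partial z}\big(z^{1-a}V(z)\big)-2u_aV(z),
\]
so that $QM_a=(M_a+2u_a)Q$. This is the Virasoro invariance of \cite{Se, WY}. Since $Q1=0$, the even polynomial $M_{f_h}\cdots M_{f_1}1$ is annihilated by $Q$, which proves \eqref{table}.
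\end{proof}

The KP equation itself is $4\partial_{(3,1)}\Phi=3\partial_{(2,2)}\Phi+\partial_{(1^4)}\Phi$ at $\ub=0$. Its table has two rows:
\[
\begin{array}{c|ccc}
f&|\cC_{(3,1)}(f)|&|\cC_{(2,2)}(f)|&|\cC_{(1^4)}(f)|\\ \hline
(4)&6&8&0\\
(2,2)&6&0&24
\end{array}
\]
The KP equation for double Hurwitz numbers, in all genera, thus reduces to the two equalities $4\cdot6=3\cdot8$ and $4\cdot6=24$.

\subsection{Uniform random coverings}

The Toda equation allows Hurwitz numbers to be computed quickly, but by itself it gives no way to construct a covering from smaller ones. Theorem~\ref{main} does.

\begin{theorem}\label{sampling}
Fix $K\ge1$. There is an algorithm, using fair random bits, with the following properties. Its input is an integer $r\ge0$ and two partitions $\mu,\nu$ of $d$ with parts at most $K$. It returns an exactly uniform element of the set of tuples $(\pi_0,\sigma_1,\dots,\sigma_r)$ in $S_d$ that generate a transitive subgroup, where the $\sigma_t$ are transpositions, $\pi_0$ has cycle type $\nu$, and $\sigma_r\cdots\sigma_1\pi_0$ has cycle type $\mu$. If this set is empty, it says so. Its expected running time is polynomial in $d$ and $r$.
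\end{theorem}

The case $K=1$ is that of simply branched coverings of degree $d$ and genus $g$, with $r=2d+2g-2$. No relation between $g$ and $d$ is assumed.

\begin{proof}
Let $h_r(\mu,\nu)$ be the number of connected coverings without marks whose entire boundary is ordinary, of type $(\mu,\nu)$. Declaring the first output and the first input to be special identifies these coverings with a set $\cX$ for which $m,n\le K$. By Theorem~\ref{main}, a uniform element of $\cX$ is obtained from a uniform element of $\cY$ and $g$ random bits, by applying the inverse bijection and discarding the auxiliary data.

To count the elements of $\cY$, first fix the permutations induced by $\pi_r$ on the output labels and by $\pi_0$ on the input labels. There are at most $(K-1)!^2$ choices. The special cycles then have length less than $K$, and can be numbered and rooted by their smallest labels. It remains to divide the steps and the boundary cycles into blocks, and to choose a signed connected covering for each block. Consider a block with $r'$ steps and boundary cycles of lengths $(\mu',\nu')$, of which $e$ are special. We need $|\mu'|=|\nu'|=:d'\geq1$, and the number of choices is then
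\begin{equation}\label{block}
2\sum_{\substack{j\ge0\\ j+e\ \text{even, positive}}}\binom{r'}{j}\,(d')^j\,h_{r'-j}(\mu',\nu'),
\end{equation}
where $j$ is the number of marks.

Singling out the block of the first remaining input gives a recursion for the total number. Its terms are products of binomial coefficients, a sum \eqref{block}, and a previous value. Its state consists of the number of remaining steps, the multiplicities of the lengths $1,\dots,K$ among the remaining ordinary inputs and outputs, and the set of remaining special cycles. For fixed $K$ there are $O((r+1)d^{2K})$ states, and polynomially many terms for each. Since $d'\le d-1$, all the numbers needed can be tabulated by induction on the degree. They have $O((d+r)\log(d+1))$ bits, so this takes polynomial time.

A uniform element of $\cY$ is now generated by the recursive method \cite{NW}. Choose each term of the recursion, and of \eqref{block}, with probability proportional to its value. This requires a uniform integer below a tabulated bound, which is obtained from fair bits with at most two trials on average. Choose uniformly the subsets, marked sheets and signs that the term counts. Then call the algorithm recursively for the connected covering in each block. The degrees of the blocks add up to $d-1$, so there are at most $d$ calls in all.

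Finally, number the sheets uniformly at random, and forget the roots and the numbering of the boundary. Each element of $\cX$ has $d!$ distinct numberings of its sheets, and every tuple has the same number of rooted, numbered boundaries. The output is therefore uniform.
\end{proof}

\subsection{Other weights}

We indicate how the other $\tau$-functions of \cite{GH} are reached. Allow two further kinds of step: the creation of a new sheet as a fixed point, and the deletion of a fixed point. They are treated as ordinary leaves of $\Gamma$, and so belong to the frame. For each prescribed sequence of kinds of steps, Theorem~\ref{main} holds with the same proof, where $2g$ is now the number of trivalent vertices minus the number of ordinary leaves.

On symmetric functions the new steps act as $U:=p_1$ and $U^*:=\partial/\partial p_1$. A transposition or a mark acts as the operator $W_N$ whose eigenvalue on the Schur function $s_\lambda$ is $\sum_{\square\in\lambda}(N+c(\square))$, where $c(\square)$ is the content. Thus \eqref{toda} holds for
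\[
\tau_N=e^{\epsilon_rX_r}\cdots e^{\epsilon_1X_1}\,e^{\sum_kp_kq_k/k},\qquad X_i\in\{U,U^*,W_N\},
\]
to first order in each $\epsilon_i$. After multiplication by $\tau_0^2$, the coefficient of $\epsilon_1\cdots\epsilon_r$ in this identity is linear in the product of the operators $X_i\otimes1+1\otimes X_i$. It therefore remains true when the $X_i$ are replaced by linear combinations of iterated commutators.

By Pieri's rule, the commutator $Y_k:=[U^*,\ad_{W_N}^kU]$ is diagonal on Schur functions. Its eigenvalue is the sum of $(N+c)^k$ over the addable boxes of $\lambda$ minus the same sum over the removable boxes, which equals
\[
N^k+\sum_{\square\in\lambda}\Big((N+c(\square)+1)^k-2(N+c(\square))^k+(N+c(\square)-1)^k\Big).
\]
The second differences of the monomials span all polynomials. So the operators $\exp(\sum_k\theta_kY_k)$ give, up to scalars, all the twists by power sums of Jucys--Murphy elements considered in \cite{GH}, as formal series in their parameters.

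The bijection of Theorem~\ref{main}, applied term by term, thus proves \eqref{toda} for this whole family. Expanding the commutators introduces signs, however. It remains open to find a bijection without signs for monotone double Hurwitz numbers and for general constellations, and also to remove the auxiliary bits from Theorem~\ref{main} while keeping a polynomial running time.

\begin{thebibliography}{99}

\bibitem{BGM} G.~Borot, A.~Giacchetto and L.~Merkens, ``A bijective topological recursion for maps'', arXiv:2608.00117.

\bibitem{CC} S.~R.~Carrell and G.~Chapuy, ``Simple recurrence formulas to count maps on orientable surfaces'', \emph{J. Combin. Theory Ser. A} \textbf{133}, 58--75 (2015).

\bibitem{CJM} R.~Cavalieri, P.~Johnson and H.~Markwig, ``Tropical Hurwitz numbers'', \emph{J. Algebraic Combin.} \textbf{32}, 241--265 (2010).

\bibitem{CFF} G.~Chapuy, V.~F\'eray and \'E.~Fusy, ``A simple model of trees for unicellular maps'', \emph{J. Combin. Theory Ser. A} \textbf{120}, 2064--2092 (2013).

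\bibitem{DYZ} B.~Dubrovin, D.~Yang and D.~Zagier, ``Classical Hurwitz numbers and related combinatorics'', \emph{Moscow Math. J.} \textbf{17}, 601--633 (2017).

\bibitem{DPS1} E.~Duchi, D.~Poulalhon and G.~Schaeffer, ``Uniform random sampling of simple branched coverings of the sphere by itself'', in \emph{Proceedings of the 25th ACM--SIAM Symposium on Discrete Algorithms} (2014).

\bibitem{DPS2} E.~Duchi, D.~Poulalhon and G.~Schaeffer, ``Bijections for simple and double Hurwitz numbers'', arXiv:1410.6521.

\bibitem{FLT} V.~F\'eray, B.~Louf and P.~Th\'evenin, ``Random generation and scaling limits of fixed genus factorizations into transpositions'', \emph{Probab. Theory Related Fields} \textbf{184} (2022).

\bibitem{GJ} I.~P.~Goulden and D.~M.~Jackson, ``The KP hierarchy, branched covers, and triangulations'', \emph{Adv. Math.} \textbf{219}, 932--951 (2008).

\bibitem{GH} M.~Guay-Paquet and J.~Harnad, ``2D Toda $\tau$-functions as combinatorial generating functions'', \emph{Lett. Math. Phys.} \textbf{105}, 827--852 (2015); arXiv:1405.6303.

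\bibitem{Jo} P.~Johnson, ``Double Hurwitz numbers via the infinite wedge'', \emph{Trans. Amer. Math. Soc.} \textbf{367}, 6415--6440 (2015).

\bibitem{Lo1} B.~Louf, ``A new family of bijections for planar maps'', \emph{J. Combin. Theory Ser. A} \textbf{168} (2019); arXiv:1806.02362.

\bibitem{Lo2} B.~Louf, ``Simple formulas for constellations and bipartite maps with prescribed degrees'', \emph{Canad. J. Math.} \textbf{73} (2021); arXiv:1904.05371.

\bibitem{NW} A.~Nijenhuis and H.~S.~Wilf, \emph{Combinatorial Algorithms}, 2nd ed., Academic Press (1978).

\bibitem{Ok} A.~Okounkov, ``Toda equations for Hurwitz numbers'', \emph{Math. Res. Lett.} \textbf{7}, 447--453 (2000).

\bibitem{OS} A.~Yu.~Orlov and D.~M.~Scherbin, ``Hypergeometric solutions of soliton equations'', \emph{Theoret. Math. Phys.} \textbf{128}, 906--926 (2001).

\bibitem{Pa} R.~Pandharipande, ``The Toda equations and the Gromov--Witten theory of the Riemann sphere'', \emph{Lett. Math. Phys.} \textbf{53}, 59--74 (2000).

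\bibitem{Sch} J.~Schabanel, ``Slit-slide-sew bijections for planar bipartite maps with prescribed degree'', arXiv:2502.07582.

\bibitem{Se} G.~Segal, ``Unitary representations of some infinite dimensional groups'', \emph{Commun. Math. Phys.} \textbf{80}, 301--342 (1981).

\bibitem{UT} K.~Ueno and K.~Takasaki, ``Toda lattice hierarchy'', \emph{Adv. Stud. Pure Math.} \textbf{4}, 1--95 (1984).

\bibitem{WY} M.~Wakimoto and H.~Yamada, ``The Fock representations of the Virasoro algebra and the Hirota equations of the modified KP hierarchies'', \emph{Hiroshima Math. J.} \textbf{16}, 427--441 (1986).

\end{thebibliography}

\end{document}
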